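\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Mb}{\mathbb M}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Qs}{\mathsf Q}
\newcommand{\Ps}{\mathsf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\pp}[1]{\par\smallskip\textbf{Proof part #1.}}

\begin{document}
\title{Sharp rate and range in the long time derivation of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the error in the Boltzmann--Grad limit for hard spheres of diameter $\e$, on any time interval on which the Boltzmann equation has a regular solution. In dimension $d\ge3$, the $L^1$ distance between the $s$-particle correlation function and the tensor power of the Boltzmann solution is comparable to $\min(1,s\e)$, for every $s\ge1$. In dimension two it is $O(s\e|\log\e|^3+s^2\e)$, and the second term is optimal. The hypotheses are those of Deng, Hani and Ma, who obtained the bound $\e^\theta$ for a small $\theta$ and $s\le|\log\e|$.

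We keep their partial expansion of cumulants, but replace the cutting algorithm by a short argument on collision trees. Large values of $s$ are reached by showing that one added sphere disturbs only $O(1)$ others.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Lanford \cite{Lan} derived the Boltzmann equation from the dynamics of hard spheres for a fraction of the mean free time. Deng, Hani and Ma \cite{DHM} removed this restriction. As long as the Boltzmann solution $f$ stays regular, they showed that the correlation function $f_s$ of $s\le|\log\e|$ spheres is within $\e^\theta$ of $f^{\otimes s}$ in $L^1$, with $\theta=3^{-d-8}/2$.

This leaves two quantitative questions: how large the error really is, and how many spheres can be observed at once before they stop looking independent. It is suggested in \cite[Remark 1.5]{DHM} that refinements of the method would give any $\theta<1$ when $s=1$, and would allow $s\le\e^{-\kappa}$ for a small $\kappa$ depending on the time. Here we answer both questions, up to constants, in all dimensions $d\ge3$.

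\subsection{Setup and the main result}
Fix $d\ge2$ and write $z=(x,v)\in\mathbb R^{2d}$ and $Z_n=(z_1,\dots,z_n)$. Two states \emph{overlap} if their positions are at distance at most $\e$. Let $\Dc_n$ be the set of $Z_n$ with no overlap. A \emph{configuration} $X$ is a finite set of states with no overlap, and $X(t)$ is its evolution by free flight and elastic collisions at distance $\e$. This flow is defined almost everywhere and preserves Lebesgue measure \cite{Ale}.

\begin{definition}[The grand canonical ensemble]
Let $f_0$ be a probability density, $\mu=\e^{1-d}$ and $\nu=\mu f_0\,dz$. The initial configuration $X$ is a Poisson process of intensity $\nu$, conditioned to have no overlap. We put $N=|X|$ and
\[
\Pi_s(X)=\mu^{-s}\sum_{z_1,\dots,z_s\in X\ \mathrm{distinct}}\delta_{(z_1,\dots,z_s)},\qquad \Pi_s(t)=\Pi_s(X(t)).
\]
The \textbf{correlation function} $f_s(t)$ is the density of $\Eb\,\Pi_s(t)$.
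\end{definition}

The Boltzmann equation is
\begin{equation}\label{boltz}
(\partial_t+v\cdot\nabla_x)f=\mathcal Q(f):=\iint((v_*-v)\cdot\omega)_+\big(f(v')f(v_*')-f(v)f(v_*)\big)\,d\omega\,dv_*,
\end{equation}
where $\omega\in\mathbb S^{d-1}$ and $v'-v=v_*-v_*'=((v_*-v)\cdot\omega)\omega$. Following \cite{DHM}, let
\[
\|g\|_{\mathrm{Bol}^\beta}=\sum_{j\in\mathbb Z^d}\ \sup_{x\in j+[-1,1]^d,\,v}e^{\beta|v|^2}|g(x,v)|.
\]
Put $\bar\e=\e$ if $d\ge3$, and $\bar\e=\e|\log\e|^3$ if $d=2$.

\begin{mainthm}\label{main}
Let $f\ge0$ solve \eqref{boltz} on $[0,T]$ with initial data $f_0$. Assume that for some $\beta_0>0$,
\begin{equation}\label{hyp}
\sup_{t\le T}\|e^{2\beta_0|v|^2}f(t)\|_{L^\infty}+\|f_0\|_{\mathrm{Bol}^{2\beta_0}}+\|\nabla_xf_0\|_{\mathrm{Bol}^{2\beta_0}}<\infty .
\end{equation}
There are $c,C,\e_0>0$, depending on $d,T,f$, such that the following hold for all $\e\le\e_0$, $t\in[0,T]$ and $s\ge1$.
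\begin{enumerate}
\item In every dimension,
\begin{equation}\label{up}
\|f_1(t)-f(t)\|_{L^1}\le C\bar\e,\qquad \|f_s(t)-f_1(t)^{\otimes s}\|_{L^1}\le Cs^2\e^{d-1}.
\end{equation}
\item If $d\ge3$, then
\begin{equation}\label{sharp}
c\min(1,s\e)\le\|f_s(t)-f(t)^{\otimes s}\|_{L^1}\le C\min(1,s\e).
\end{equation}
\item If $d=2$, the lower bound in \eqref{sharp} holds, and the upper bound holds with right hand side $C(s\bar\e+s^2\e)$. If moreover $t>0$ and $\mathcal Q(f(t))\ne0$, there is $c_t>0$ such that
\begin{equation}\label{low2}
\|f_s(t)-f(t)^{\otimes s}\|_{L^1}\ge c_ts^2\e\qquad\text{for }\e\le c_t,\quad 2\le s\le c_t\e^{-1/2}.
\end{equation}
\end{enumerate}
\end{mainthm}

\begin{remark}
(1) For $d\ge3$, convergence to $f^{\otimes s}$ holds if and only if $s\e\to0$. In dimension three this threshold is the square root of the number of spheres.

(2) The theorem of \cite{DHM} is stated with $f^{\otimes s}\one_{\Dc_s}$ in place of $f^{\otimes s}$. The two differ by $O(s^2\e^d)$ in $L^1$, so our upper bounds apply to both.

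(3) The lower bound in \eqref{sharp} comes from the excluded volume. The bound \eqref{low2} comes from correlations created by collisions. For $d=2$ and $s\ll|\log\e|^3$ our bounds differ by a power of $|\log\e|$, and we do not claim that the exponent $3$ is optimal. We do not track the dependence on $T$.
\end{remark}

\subsection{Background and history}
For short times, explicit rates were obtained by Gallagher, Saint-Raymond and Texier \cite{GST}. Pulvirenti and Simonella \cite{PS17} reached $s\le\e^{-\alpha}$ for a small $\alpha$, and Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS23} described the fluctuations and large deviations.

For long times, the theorem of \cite{DHM} was carried over to the torus in \cite{DHM25}; see \cite{BGSS26} for an exposition. Deng, Jiang and Wu \cite{DJW} extended it to short range potentials, again with error $\e^\theta$ and $s\le|\log\e|$. The preprint \cite{OAI1} treats stable radial potentials for fixed $s$. According to \cite{DJW}, it gives no rate, and it also avoids the cutting algorithm, by an expansion over interaction components. The preprint \cite{OAI2} proves a central limit theorem for hard spheres on the same time intervals, centered at the exact mean. We know of no earlier long time result with the optimal rate or the optimal range of $s$.

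\subsection{Main ideas of the proof}
\subsubsection{The partial expansion}
We take from \cite{DHM} the division of $[0,T]$ into layers, and the rule that only cumulants are expanded into earlier layers. Inside a layer we use Lanford's trees, with a cancellation between recollisions and overlaps in the spirit of \cite{PS17}. The series are truncated by pruning, as in \cite{BGS}. Each line of a cumulant then costs a large constant. It can end only by picking up a small factor or by touching another particle.

\subsubsection{Forks}
We do not list the recollision graphs, so it is enough to gain an arbitrarily small \emph{constant} from each such contact. A tree with many contacts has many \emph{forks}, that is, vertices with a contact below each of their two branches. If few forks are minimal, the tree is thin, and the ordering of the collision times makes its weight small. If many are minimal, they carry disjoint subtrees, and the first contact in each one costs a power of $\e$.

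This last step fails when a particle is created in a crowd. Fast crowds are controlled by a convex variant of the virial identities of \cite{Vas,Ill,Den}, and slow crowds by Liouville's theorem. The outcome is a bound $f_k\lesssim C^k$ for all $t\le T$, up to a tiny error in $L^1$.

\subsubsection{From few particles to many}
That bound implies that the empirical measure at time $t$ is exponentially close to a polynomial of low degree in the initial configuration. By Markov's inequality for polynomials, each final state depends on few initial spheres. This is the device used in \cite{NS} to bound the sensitivity of a Boolean function by its degree. We deduce that one sphere affects few others, and a covariance inequality gives the second bound in \eqref{up}. For mean field dynamics, such inequalities were used to estimate correlations by Duerinckx \cite{Due}.

\subsection{Parameters and notations}
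The only result we use from \cite{DHM} is its Proposition A.1: under \eqref{hyp}, the $\mathrm{Bol}^{\beta_0}$ norms of $f(t)$ and $\nabla_xf(t)$ are bounded on $[0,T]$. Let $w_t(x)=\sum_ja_j(t)e^{-|x-j|}$, where $a_j(t)$ are the terms of the $\mathrm{Bol}^{\beta_0}$ norm of $f+|\nabla_xf|$. Put $w=C(w_0+\int_0^Tw_t\,dt)$ and $b=\beta_0/2$. The mild form of \eqref{boltz} and of its gradient gives, for $t\le T$,
\begin{equation}\label{w}
f+|\nabla_xf|\le G_b:=w(x)e^{-b|v|^2},\qquad w\in L^1\cap L^\infty,\qquad w(x)\le e^{|x-y|}w(y).
\end{equation}
We set $\beta=b/16$ and $G=G_\beta$. The norm $\|\cdot\|$ is the $L^1$ or total variation norm.

We use a coarse time step $\tau=T/L$, a fine step $h_0$ dividing $\tau$, and a large integer $K$, chosen in this order. In Sections \ref{s:hist}, \ref{s:est} and \ref{s:cum}, constants $C$ depend on none of these, and constants $C_L$ depend on $L$ only. Elsewhere $C$ may depend on all three. A quantity is \textbf{polylogarithmic} if it is at most $|\log\e|^a$ for an arbitrary fixed $a$. The letter $\Lambda$ stands for such a quantity. We always take $\e$ small. How small may depend on $a$ and on all parameters, but the constants do not depend on $a$.

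\subsection{The rest of this paper}
Section \ref{s:hist} sets up the expansions. Section \ref{s:main} states the main estimates and deduces the upper bounds. These estimates are proved in Sections \ref{s:est}--\ref{s:inf}, and the lower bounds in Section \ref{s:low}.

\section{Histories and the pruned expansion}\label{s:hist}

\subsection{Perturbed ensembles}
The law of $X$ satisfies the Georgii--Nguyen--Zessin identity, which follows at once from its definition:
\begin{equation}\label{gnz}
\Eb\sum_{Z_k\subset X}F(Z_k,X\setminus Z_k)=\int\Eb\big[F(Z_k,X)\one_{X\cup Z_k\text{ has no overlap}}\big]\,\nu^{\otimes k}(dZ_k).
\end{equation}
The sum is over ordered tuples. In particular $\|f_k\|\le1$, and so $\Eb e^{uN}\le\exp(\mu(e^u-1))$ for $u\ge0$. Since $y^j\le e^{j(y-1)}$, this gives
\begin{equation}\label{mom}
\Eb(N/\mu)^j\le e^{j^2/\mu}\qquad(j\le\mu).
\end{equation}

Fix a small $\lambda>0$. Let $Y$ be an independent Poisson process of intensity $\lambda\nu$, and let $Y'$ consist of its points that overlap no other point of $X\cup Y$. For $p\in[1-\lambda,1]$ and $q\in[0,1]$, form $X^{p,q}$ by keeping each point of $X$ with probability $p$ and each point of $Y'$ with probability $q$. We call these the \textbf{perturbed ensembles}; they include $X=X^{1,0}$. All of them satisfy $\Eb|X^{p,q}|^j\le(C\mu)^j$ for $j\le\mu$.

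Let $B_i$ be the set of states overlapping $z_i$. By \eqref{gnz} and Mecke's formula, the initial correlation functions of $X^{p,q}$ on $\Dc_k$ are
\[
f_k(0)=f_0^{\otimes k}\,\Eb\prod_{i\le k}\chi_i,\qquad \chi_i=\one_{X\cap B_i=\emptyset}\,(p+q\lambda\one_{Y\cap B_i=\emptyset}).
\]
So the cumulant $E^0_k:=\sum_{J\subset[k]}(-f_0)^{\otimes J^c}f_J(0)$ equals $f_0^{\otimes k}\,\Eb\prod(\chi_i-1)$. Among any $j$ of the sets $B_i$, at least $5^{-d}j$ are pairwise disjoint, and $\nu(B_i)\le C\e$. Since $|\chi_i-1|\le\lambda+\one_{X\cap B_i\ne\emptyset}$, we get on $\Dc_k$
\begin{equation}\label{init}
|E_k^0|\le(2\lambda)^kf_0^{\otimes k},\qquad\text{and}\qquad |E^0_k|\le(C\e)^{\lceil5^{-d}k\rceil}f_0^{\otimes k}\ \text{ if }(p,q)=(1,0).
\end{equation}

\subsection{Histories}
Cut $[0,t]$ at the multiples of $\tau$ into \textbf{layers} $[\tau_{\ell-1},\tau_\ell]$.

\begin{definition}\label{d:hist}
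A \textbf{history} with $k$ roots and $n$ particles is a motion built backward from time $t$. Words such as first, before and after refer to this order of construction, unless we speak of forward time.
\begin{enumerate}
\item The roots $1,\dots,k$ start from $Z_k\in\Dc_k$. Particle $j>k$ is created at time $t_j$, where $t>t_{k+1}>\dots>t_n$. It has a \textbf{parent} $a_j<j$ present at that time, position $x_{a_j}+\e\omega_j$, and velocity $v_j$.
\item Let $u$ be the velocity of the parent and $\kappa_j=(v_j-u)\cdot\omega_j$. If $\kappa_j>0$ the creation is a \textbf{gain}, and the two velocities are at once replaced by $u+\kappa_j\omega_j$ and $v_j-\kappa_j\omega_j$. Otherwise it is a \textbf{loss}. In both cases the two particles then move apart.
\item A \textbf{schedule} gives the layer of each creation. It deletes each particle at one of the times $\tau_\ell$, in its \textbf{terminal state}. It also declares each particle in each layer \textbf{real} or \textbf{ghost}. A child is created with the status of its parent, and ghosts are deleted at the bottom of their layer.
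\item Real particles collide elastically with each other and never overlap, except at collisions and creations. Ghosts move freely between creations.
\item A \textbf{contact} is a time at which two particles are at distance at most $\e$, other than a parent and its child at the moment of creation.
\end{enumerate}
\end{definition}

We integrate histories against $\prod_{j>k}dt_j\,d\omega_j\,dv_j$ and sum over the parents. The number $\Ec=\sum_{j\le n}|v_j|^2$ bounds the sum of the squared speeds at any time, and equals that sum over the terminal states. For fixed parents and schedule, the map from $Z_k$ and the creation variables to the terminal states has Jacobian
\begin{equation}\label{jac}
\prod_{j>k}\e^{d-1}|\kappa_j|.
\end{equation}
Indeed, the $j$-th factor comes from passing from $(t_j,\omega_j,v_j)$ to the line of flight of the new particle, while free flights and reflections preserve measure. This map need not be injective \cite{PS15}.

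\subsection{The Duhamel series}
On an interval of length $h$, consider histories in which all particles are real and are deleted at the bottom. Let $Q_{k,n}g(Z_k)$ be the integral over them of $\prod\kappa_j$ times $g$ at the terminal states. Define $|Q|_{k,n}$ in the same way with $|\kappa_j|$.

We use the classical series solution of the BBGKY hierarchy \cite{Lan,GST,PS15}. It states that for an absolutely continuous law with boundedly many spheres, $f_k(t+h)=\sum_nQ_{k,n}f_n(t)$ almost everywhere.

\begin{lemma}[Lanford's bound]\label{l:lan}
If $\beta/2\le\beta'-\delta<\beta'\le b$ and $h^2\le\delta$, then
\[
|Q|_{k,n}G_{\beta'}^{\otimes n}\le C^n(h/\sqrt\delta)^{n-k}G_{\beta'-\delta}^{\otimes k}.
\]
The same holds for histories made of ghosts, also when $\e=0$.
\end{lemma}
\begin{proof}
Let $m=n-k$. The roots travel a total distance at most $h\sqrt{k\Ec}$. By \eqref{w}, the terminal factor is at most $C^ne^{-(\beta'-\delta/2)\Ec}\prod_{i\le k}w(x_i)$. Sum over the parents from the last creation to the first, using $\sum_{a_j}|\kappa_j|\le\langle v_j\rangle\sqrt{n(n+\Ec)}$. The times contribute $h^m/m!$. Conclude with $(n+\Ec)^{m/2}e^{-\delta\Ec/2}\le C^n(m/\delta)^{m/2}$ and $n^m\le e^nm!$.
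\end{proof}

We also need a pathwise form of the series. Define the kernel
\[
\Qs_{k,n}(Z_n)=\frac{\mu^n}{n!}\sum_{B\subset Z_n}(-1)^{n-|B|}\Pi_k(B(h)).
\]
M\"obius inversion gives $\Pi_k(t+h)=\sum_{n\ge k}\Qs_{k,n}\Pi_n(t)$. Every finite sequence of bounded, compactly supported, symmetric functions on the $\Dc_n$ is the sequence of correlation functions of a signed measure with boundedly many spheres. Comparing the two series, we see that $\Qs_{k,n}=Q_{k,n}$ on symmetric functions. So the variation of the kernel satisfies $|\Qs_{k,n}|g\le|Q|_{k,n}g$ for symmetric $g\ge0$. Counting the subsets $B$ also gives
\begin{equation}\label{l1}
\|\Qs_{k,n}(Z_n)\|\le(2\mu)^{n-k}.
\end{equation}

For a function $g$ of $k$ states, let $[g]_{\beta'}$ be the infimum of all $A$ such that
\[
|g|\le A\,G_{\beta'}^{\otimes k}+r\qquad\text{for some $r$ with }\|r\|\le A\e^{dk}.
\]
Note that $\|g\|\le C^k[g]_{\beta'}$. Since $\mu\e^d=\e$, Lemma \ref{l:lan} and \eqref{l1} give, for $h\le h_0$ and $\delta=\beta h_0/(2T)$,
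\begin{equation}\label{cont}
\big[\,|\Qs_{k,n}|g\,\big]_{\beta'-\delta}\le C^nh_0^{(n-k)/2}[g]_{\beta'}.
\end{equation}

\subsection{Pruning}
Given a constant $C_*$, say that a time $t$ is \textbf{controlled} if $[f_n(t)]_\beta\le C_*^n$ for all polylogarithmic $n$. In this subsection $h_0$ is small in terms of $C_*$, and the ensemble is any of the perturbed ones.

\begin{lemma}\label{l:step}
Let $t$ be controlled, $h\le h_0$, and $M\ge k$ polylogarithmic. Put $m=M\lceil|\log\e|^2\rceil$. Then
\[
\Eb\Big|\Pi_k(t+h)-\sum_{n\le M}\Qs_{k,n}\Pi_n(t)\Big|\le\sum_{M<n\le km}|\Qs_{k,n}|f_n(t)+r,\qquad\|r\|\le2^{-M}\e^{dk}.
\]
\end{lemma}
\begin{proof}
Let $\mathcal T_{k,n}$ be the set of terminal configurations, in any order, of the histories defining $Q_{k,n}$. The kernel $\Qs_{k,n}$ vanishes almost everywhere off $\mathcal T_{k,n}$. We claim that if $n>km$, almost every element of $\mathcal T_{k,n}$ has a subset in $\mathcal T_{1,n'}$ with $m<n'\le2m$.

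Follow the history forward in time. The \emph{ancestors} of a particle at a given moment are the particles joined to it by a chain of collisions and creations with increasing times, itself included. Every particle is finally an ancestor of some root, so some root has more than $m$ ancestors. At the first moment when a surviving particle $y$ has more than $m$ ancestors, it has at most $2m$. Keep each of them up to the last event through which it is joined to $y$. Regard that event as its creation, counting a collision as a gain, and let $y$ continue freely. This is a history with root $y$, which proves the claim.

Let $\Omega$ be the event that the configuration at time $t$ has such a subset. By \eqref{jac} and Lemma \ref{l:lan},
\[
\Pb(\Omega)\le\sum_{m<n\le2m}\frac{\mu^n}{n!}\int_{\mathcal T_{1,n}}f_n(t)\le\sum_{n>m}C_*^n\big(\mu C^nh_0^{n-1}+\e^n\big)\le C\mu4^{-m}.
\]
Off $\Omega$, the pathwise series stops at $n=km$. On $\Omega$, the remainder has mass at most $C^M(1+N)^M$ by \eqref{l1}. The expectation of that part is at most $(C\mu)^M\Pb(\Omega)^{1/2}\le2^{-M}\e^{dk}$.
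\end{proof}

Cut $[0,t]$ at the multiples of $h_0$ into steps $1,\dots,J$, numbered from the top. The \textbf{pruned expansion} is
\begin{equation}\label{pruned}
\Ps_k^M=\sum_{n_1\le KM}\ \sum_{n_2\le K^2M}\cdots\sum_{n_J\le K^JM}\Qs_{k,n_1}\Qs_{n_1,n_2}\cdots\Qs_{n_{J-1},n_J}\Pi_{n_J}(0).
\end{equation}

\begin{proposition}\label{p:prune}
Suppose that all multiples of $h_0$ less than $t$ are controlled, and that $K$ is large in terms of $h_0$. Then for polylogarithmic $M\ge k$,
\[
\Eb\|\Pi_k(t)-\Ps^M_k\|\le C^k2^{-M}.
\]
\end{proposition}
\begin{proof}
The difference is the sum over $i$ of the remainder of Lemma \ref{l:step} in step $i$, transported by the kernels of steps $i-1,\dots,1$. That remainder has order at most $K^{i-1}M$ and threshold $K^iM$. By \eqref{cont}, its expected variation has norm at most $2h_0^{-K^{i-1}M/2}2^{-K^iM}$. The transport multiplies this by at most $C^{K^{i-1}M}$. The total loss in the Gaussian exponent is at most $\beta/2$. For large $K$ the $i$-th term is thus at most $2^{-K^iM/2}$ in the norm $[\,\cdot\,]_{\beta/2}$. Sum over $i$.
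\end{proof}

\section{Statements of the main estimates}\label{s:main}

\begin{proposition}\label{p:apriori}
There are $\lambda,C_*,h_0,K$, as required in Proposition \ref{p:prune}, such that every $t\in[0,T]$ is controlled for every perturbed ensemble. For the original ensemble, $\|f_1(t)-f(t)\|\le C\bar\e$.
\end{proposition}

Let $\Mb(dX,dz)=\one_{z\text{ overlaps no point of }X}\,\Pb(dX)\,\nu(dz)$. This measure has mass at most $\mu$. Write $D_zF(X)=F(X\cup\{z\})-F(X)$. Let $\Delta_t(X,z)$ be the size of the symmetric difference of the sets $X(t)$ and $(X\cup\{z\})(t)$.

\begin{proposition}\label{p:damage}
For every integer $a\ge1$ and all $t\le T$, we have $\int\Delta_t^a\,d\Mb\le C_a\mu$.
\end{proposition}

\begin{proposition}\label{p:cov}
Let $F$ and $F'$ map configurations to finite signed measures, with mass bounded by a polynomial in $N$. Then
\[
\|\Eb(F\otimes F')-\Eb F\otimes\Eb F'\|\le2\Big(\int\|D_zF\|^2d\Mb\Big)^{1/2}\Big(\int\|D_zF'\|^2d\Mb\Big)^{1/2}.
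\]
\end{proposition}

\begin{proof}[Proof of the upper bounds in Theorem \ref{main}, assuming Propositions \ref{p:apriori}--\ref{p:cov}]
The first bound in \eqref{up} is part of Proposition \ref{p:apriori}. The second is trivial unless $s^2\le\mu$, which we now assume. Put $\Pi=\Pi_1(t)$. For $j\le s$,
\[
\|D_z\Pi^{\otimes j}\|\le j\mu^{-1}\Delta_t\big((N+1)/\mu\big)^{j-1}.
\]
By Proposition \ref{p:damage} with $a=4$, \eqref{mom} and Cauchy--Schwarz, $\int\|D_z\Pi^{\otimes j}\|^2d\Mb\le Cj^2/\mu$. Proposition \ref{p:cov} gives
\[
\|\Eb\Pi^{\otimes(j+1)}-\Eb\Pi^{\otimes j}\otimes f_1\|\le Cj/\mu.
\]
As $\|f_1\|\le1$, summing over $j$ gives $\|\Eb\Pi^{\otimes s}-f_1^{\otimes s}\|\le Cs^2/\mu$. The tuples with a repeated particle contribute $\|\Pi^{\otimes s}-\Pi_s(t)\|\le s^2\mu^{-1}(N/\mu)^{s-1}$. With \eqref{mom}, this proves \eqref{up}.

It follows that $\|f_s-f^{\otimes s}\|\le C(s\bar\e+s^2\e^{d-1})$. The left side is also at most $2$. If $d\ge3$ and $s\e\le1$, then $s^2\e^{d-1}\le s\e$. This gives the remaining upper bounds.
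\end{proof}

\section{Estimates for histories}\label{s:est}

Give each history the \textbf{weight}
\[
e^{-4\beta\Ec}\prod_{i\le k}w(x_i)\prod_{j>k}|\kappa_j|.
\]
For a class $\Cc$ of histories with $k$ roots and $n$ particles, let $W(\Cc)$ be the integral of the weight, summed over parents and schedules. It is a function of $Z_k$. Let $k_\ell$ be the number of particles that enter layer $\ell$ from above.

The \textbf{new velocities} of a creation are that of the child just after it and, for a gain, that of the parent. Suppose $|u|,|v_j|\le R$ with $R\ge1$, and write $v_j-u=\kappa_j\omega_j+y$. A new velocity is $u+\xi$, where $\xi$ is $\kappa_j\omega_j$, $y$ or $v_j-u$. By polar coordinates, $\xi$ has on $|\xi|\le2R$ a density at most
\begin{equation}\label{dens}
CR^d|\xi|^{1-d}\ \text{ under }d\omega_jdv_j,\qquad CR^{d+1}|\xi|^{-\max(1,d-2)}\ \text{ under }|\kappa_j|\,d\omega_jdv_j.
\end{equation}

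\subsection{Counting estimates}
\begin{lemma}\label{l:count}
\begin{enumerate}
\item If $\max_\ell k_\ell\le\rho$ on $\Cc$, then $W(\Cc)\le2^LC^{n+L\rho}\tau^{(n-k)/2}G^{\otimes k}$. In particular, $W(\Cc)\le C_L^nG^{\otimes k}$ for every class.
\item Let $S$ be a set of creation indices. Suppose that on $\Cc$, for each $j\in S$, the parent $a_j$ lies in a set of at most $\gamma n$ labels, determined by $Z_k$, the schedule, $t_j$ and the previous creations. Then $W(\Cc)\le C_L^n\gamma^{|S|/2}G^{\otimes k}$.
\item Let $k=1$, and suppose that every history in $\Cc$ has a contact. Then the bounds in (1) and (2) hold with an extra factor $C_Ln^C\bar\e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split according to the integer $R\ge1$ with $R-1<\sqrt\Ec\le R$. Then $e^{-4\beta\Ec}\le Ce^{-\beta R^2}e^{-2\beta\Ec}$.

\emph{Proof of (1).} Let layer $\ell$ contain $m_\ell$ creations and $n_\ell=k_\ell+m_\ell$ particles, so $\sum n_\ell\le n+L\rho$. There are at most $2^LC^{n+L\rho}$ schedules. Fix one, and fix the creation times. Treat the creations from the last to the first. If the parent ranges over a set $A$, then
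\begin{equation}\label{one}
\sum_{a_j\in A}\int|\kappa_j|e^{-2\beta|v_j|^2}d\omega_jdv_j\le C\sqrt{|A|(n_\ell+R^2)}.
\end{equation}
Here $|A|\le n_\ell$. The times contribute $\prod\tau^{m_\ell}/m_\ell!$, and
\[
(n_\ell+R^2)^{m_\ell/2}e^{-\beta R^2/(2L)}\le C^{n_\ell}(Lm_\ell)^{m_\ell/2}.
\]
So layer $\ell$ contributes at most $C^{n_\ell}(\tau\sqrt L)^{m_\ell}$, where $\tau\sqrt L=\sqrt{T\tau}$. A factor $e^{-\beta R^2/2}$ is left for the sum over $R$.

\emph{Proof of (2).} There are $C_L^n$ schedules. Argue as above, with $n$ in place of $n_\ell$ and with $T^{n-k}/(n-k)!$ for the times. For $j\in S$, use $|A|\le\gamma n$ in \eqref{one}.

\emph{Proof of (3).} Until the first contact, each velocity is that of the root or a new velocity of some creation. Let $j$ be the last creation that set the velocity of one of the two particles in the first contact. A parent and its child move apart. So a particle leaving creation $j$ with a new velocity $v'$ meets a particle $i<j$, $i\ne a_j$, whose velocity $u_i$ was set before $j$.

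Let $r=|x_i-x_{a_j}|$ at time $t_j$. Either $r\le4\e$, or $v'$ lies within $CR\e/r$ of the line through $u_i$ with direction $x_i-x_{a_j}$. By \eqref{dens}, the integral of $|\kappa_j|$ over such $(\omega_j,v_j)$ is at most
\[
CR^C\phi(r/\e),\qquad \phi(y)=(1+y)^{-\min(2,d-1)}\log(2+y).
\]
As $t_j$ varies below the previous creation time, $x_i-x_{a_j}$ moves on a line with a constant velocity $V$. Integrating in $t_j$ gives $CR^C\min(1,\e'/|V|)$. Here $\e'=\e$ if $d\ge3$, and $\e'=\e|\log\e|^2$ if $d=2$.

Let $j'<j$ be the last creation that set the velocity of $i$ or of $a_j$. It exists because there is only one root. Either $|V|$ is the relative speed of the pair in creation $j'$, or $\pm V$ is a new velocity of $j'$ minus a velocity set before $j'$. In both cases \eqref{dens} gives
\[
\int|\kappa_{j'}|\min(1,\e'/|V|)\,d\omega_{j'}dv_{j'}\le CR^C\bar\e .
\]
For $d\ge3$ this uses $\max(1,d-2)+1<d$. For $d=2$ it costs one more logarithm.

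Now fix $(j,j',i,a_j,a_{j'})$, in at most $n^5$ ways, and repeat the proof of (1) or (2). At $j$ and $j'$, use the bounds just obtained in place of \eqref{one}. The right side of \eqref{one} is at least $1$ when $A\ne\emptyset$, so nothing is lost by omitting it. Leaving out $t_j$ from the volume of the times costs at most $n/\tau$. The factor $R^C$ is absorbed in the sum over $R$.
\end{proof}

\subsection{Two geometric lemmas}
\begin{lemma}\label{l:vir}
Let at most $n$ real particles and ghosts move with speeds at most $R$, on an interval with no creation or deletion. For every $r>0$,
\[
\int\sum_{i\ne j}\one_{|x_i-x_j|\le r}|v_i-v_j|^2\,dt\le Cn^2Rr.
\]
Also, the normal relative speeds at the collisions have sum at most $Cn^2R$.
\end{lemma}
The second assertion is a form of an estimate of Serre \cite{Ser}.
\begin{proof}
Let $\psi(x)=\sqrt{r^2+|x|^2}$ and $\Psi=\sum_{i\ne j}\psi(x_i-x_j)$. Then $\Psi'=2\sum_iv_i\cdot F(x_i)$, where $F(x)=\sum_l\nabla\psi(x-x_l)$, and $|\Psi'|\le2n^2R$. Between collisions, $\Psi''\ge cr^{-1}\sum\one_{|x_i-x_j|\le r}|v_i-v_j|^2$. At a collision with $x_i-x_j=\e\omega$ and normal speed $\kappa$, the jump of $\Psi'$ is $2\kappa\,\omega\cdot(F(x_i)-F(x_j))$. By convexity each term $l$ contributes a nonnegative amount. When $r=\e$, the terms $l=i,j$ contribute at least $\kappa$. Both claims follow.
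\end{proof}

The next lemma is the usual estimate for dynamical clusters; compare \cite{BGSS22}.

\begin{lemma}\label{l:clu}
Let $m$ particles, each carrying at most two trajectories, evolve for a time $h$ by a deterministic, translation invariant rule. Suppose that two particles affect each other only when two of their trajectories are at distance $\e$, and call them \textbf{linked} if this happens. Suppose that the squared speeds have sum at most $V^2$, also when groups of particles evolve in isolation. Fix all initial data except the positions of particles $2,\dots,m$. The set of these positions for which the graph of links is connected has measure at most
\[
(C\e^{d-1}m^{3/2}Vh)^{m-1}/(m-1)!.
\]
\end{lemma}
\begin{proof}
Put $A=C\e^{d-1}m^{3/2}V$. Suppose that at time $s$ the particles form $j$ groups with given internal states. We claim that the relative translations for which all groups merge by time $h$ have measure at most $(A(h-s))^{j-1}/(j-1)!$.

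Until the first merger the groups evolve in isolation. Parametrize the relative translation of the first two groups to merge by the time $s'$ of the link and its direction. For trajectories with velocities $u$ and $u'$, the Jacobian is at most $\e^{d-1}|u-u'|$. The sum of these over all pairs is at most $C\e^{d-1}m^{3/2}V$. Apply the claim to the $j-1$ groups at time $s'$, and integrate over $s'\in[s,h]$.
\end{proof}

\subsection{Histories with many forks}
An \textbf{edge} is a piece of the trajectory of a particle between consecutive creations in which it takes part, or between these and its endpoints. The edges form a binary forest, with one edge above each creation and two below it. A creation is a \textbf{fork} if each of its two lower edges has a contact on it or below it. A fork is \textbf{minimal} if there is no fork below it. If $j$ pairwise incomparable edges have contacts, there are at least $j-k$ forks.

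\begin{proposition}\label{p:fork}
Given $\alpha,\theta\in(0,1)$ and $L$, there is $c>0$ with the following property. For polylogarithmic $n$, the histories with at least $\alpha n$ forks are covered by two classes such that
\[
W(\Cc')\le\theta^nG^{\otimes k},\qquad\|W(\Cc'')\|\le\e^{cn}.
\]
If $k=1$, then also $\|W(\Cc')\|\le\bar\e\,\theta^n$.
\end{proposition}
\begin{proof}
We choose small constants $\gamma_1\gg\gamma_2$. Call a particle \emph{twinned} if another particle present has a velocity within $\e^{1/20}$ of its own. Call creation $j$ \emph{crowded} if one of the following holds, where (b) and (c) refer to the moment just before it:
\begin{enumerate}
\item[(a)] the next creation occurs within time $\e^{1/4}$;
\item[(b)] some particle within distance $\e^{1/5}$ of the parent has relative speed at least $\e^{1/20}$;
\item[(c)] the parent is twinned.
\end{enumerate}
Every history under consideration falls under one of the five parts below. Parts 1 and 2 form $\Cc'$, and the others form $\Cc''$.

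\pp{1: at most $\gamma_1n$ minimal forks}
Record the set $S$ of forks. For each edge, record whether there is a fork at or below its lower end. There are at most $8^n$ records. The edges present at a given time are incomparable, so at most $\gamma_1n$ of them have a positive record. The parent of a fork is on one of these edges. By Lemma \ref{l:count} (2), the weight is at most $C_L^n\gamma_1^{\alpha n/2}G^{\otimes k}$.

\pp{2: at least $\gamma_1n/6$ creations of type (c), and at most $\gamma_2n$ twinned particles just before each creation}
Sum over the set $S$ of these creations. By Lemma \ref{l:count} (2), the weight is at most $C_L^n\gamma_2^{\gamma_1n/12}G^{\otimes k}$.

When $k=1$, Lemma \ref{l:count} (3) gives the extra factor $\bar\e$ in both parts. Choosing $\gamma_1$ and then $\gamma_2$ small gives the bounds for $\Cc'$.

In the remaining parts we will gain a factor $\e^{cn}$, so we can afford to lose $\Lambda^n$. By the proof of Lemma \ref{l:count}, histories with $\Ec>n|\log\e|^2$ have total weight at most $\e^n$. So we may assume that all speeds are at most $\Lambda$, and bound $|\kappa_j|$ by $\Lambda$. We may also fix the parents, the schedule, which creations are gains, and any bounded number of ordered sets of indices. Each creation then contributes at most $\Lambda$ to the integral, and so does each root.

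\pp{3: at least $\gamma_1n/6$ creations of type (a), or of type (b)}
Integrate from the last creation to the first. Type (a) confines $t_{j+1}$ to an interval of length $\e^{1/4}$. For type (b), continue the motion after the previous creation without creating any particle. By Lemma \ref{l:vir}, the possible times $t_j$ have measure at most $\Lambda\e^{1/5}\e^{-1/10}$. The total is at most $\Lambda^n\e^{\gamma_1n/60}$.

\pp{4: more than $\gamma_2n$ twinned particles just before some creation}
Fix that creation and its time $s$, and integrate out everything from it on. We are left with a history on $[s,t]$ with $n'$ particles. Use the states at time $s$ as terminal states of the particles present then. Let $I_1$ and $I_2$ be the integrals over these histories, and over $Z_k$, of $\prod_{i\le k}w(x_i)$ times $\prod|\kappa_i|$ and $\prod\kappa_i^2$ respectively. By Cauchy--Schwarz, $I_1\le\Lambda^nI_2^{1/2}$. The extra factors $|\kappa_i|$ in $I_2$ will pay for the lack of injectivity in \eqref{jac}.

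Given numbers $\vartheta_i>0$, define a forward motion from the terminal states as follows. Each particle appears at its time of deletion, and real particles collide. For each $i>k$, during the layer of its creation, add up the normal relative speeds at the moments when $i$ and $a_i$ reach distance $\e$ while approaching. When this sum first exceeds $\vartheta_i$, remove $i$. Scatter the pair before doing so if the creation is a gain.

A given history is reproduced by this rule when each $\vartheta_i$ lies in a certain interval of length $|\kappa_i|$. These intervals lie in $[0,\Lambda]$. For real pairs this follows from Lemma \ref{l:vir}. For ghosts it holds because their trajectories have at most $n$ straight pieces. For fixed $\vartheta$, a reproduced history is determined by its terminal states. So \eqref{jac} gives
\[
I_2\le\Lambda^n\mu^{n'-k}\sup_\vartheta\int\prod_{i\le k}w(x_i)\,d(\text{terminal states}),
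\]
where the integral is over the terminal states of reproduced histories.

Fix the terminal velocities. The forward rule satisfies the hypotheses of Lemma \ref{l:clu}. Each component of its graph of links contains a root, so there are at most $k$ components. Apply the lemma to each component, and integrate its overall translation against one factor $w$. The positions then contribute at most $\Lambda^n\mu^{k-n'}$.

The twinned particles span a forest with at least $\gamma_2n/2$ edges, along each of which the velocities differ by at most $\e^{1/20}$. So the velocities contribute at most $\Lambda^n\e^{d\gamma_2n/40}$. Hence $I_1\le\Lambda^n\e^{d\gamma_2n/80}$.

\pp{5: more than $\gamma_1n$ minimal forks, and at most $\gamma_1n/2$ crowded creations}
The \emph{bush} of a minimal fork consists of the fork, the edge of the child, and everything below that edge. For a gain we also include the lower edge of the parent and everything below it. Bushes are disjoint, none lies below another, and each has a contact. Until its first contact, every velocity in a bush is a new velocity of one of its creations.

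Choose $m\ge\gamma_1n/2$ bushes with no crowded creation. Let $s_i$ be the time of the first contact of bush $i$, and choose a partner in that contact. Number the bushes so that $s_1\ge\dots\ge s_m$. Call bush $i$ \emph{good} if its partner is not in a bush of larger index. A bush can fail to be good only in case of a tie. Breaking ties by a fixed order or by its reverse, we can make at least half of the bushes good.

Fix these choices, $Z_k$, and all creation times. Let $\Omega_i$ be the variables $(\omega_j,v_j)$ of bush $i$, and $\Omega_0$ those outside the $m$ bushes. Let $H_i$ be the history with bushes $i,\dots,m$ removed, continued for as long as it is defined. It depends only on $\Omega_0,\dots,\Omega_{i-1}$. The removed bushes have no contact before $s_i$. So on $[s_i,t]$ all positions outside them agree with those in $H_i$, and bush $i$ moves freely between its creations.

Let bush $i$ be good. The velocity of its particle in the first contact was set by a creation $j$ of the bush. If the partner is in the same bush, choose $j$ as the later of the two such creations. They differ, because a parent and its child move apart. Since $j$ is not crowded, no other particle is within $\e^{1/5}$ of its parent, and no creation follows within time $\e^{1/4}$. Hence $s_i\le t_j-\e^{1/4}$. So a new velocity $v'$ of creation $j$ satisfies
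\begin{equation}\label{hit}
|x_{a_j}(t_j)-(t_j-s)v'-y(s)|\le2\e\qquad\text{for some }s\le t_j-\e^{1/4}.
\end{equation}
Here $y$ is a trajectory of $H_i$, or a line of flight started in bush $i$ before creation $j$. There are at most $Cn$ such curves. They are $\Lambda$-Lipschitz and do not depend on $(\omega_j,v_j)$.

Discretizing $s$ with step $\e/\Lambda$, we cover the solutions $v'$ of \eqref{hit} by $\Lambda/\e$ balls of radius $C\e^{3/4}$. These have total volume at most $\Lambda\e^{1/2}$. By the first bound in \eqref{dens}, the corresponding $(\omega_j,v_j)$ have measure at most $\Lambda\e^{1/(2d)}$.

The event that \eqref{hit} holds for some creation $j$ of bush $i$, with the bush moving freely, depends only on $\Omega_0,\dots,\Omega_i$. Integrating in $\Omega_m,\dots,\Omega_1$ in this order gives the bound $\Lambda^n\e^{m/(4d)}$. This completes the proof.
\end{proof}

\section{The cumulant expansion}\label{s:cum}

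In this section we prove Proposition \ref{p:apriori}. Fix a perturbed ensemble, a time $t$, and a polylogarithmic $k_0$. Put $M=k_0\lceil|\log\e|^2\rceil$.

\subsection{The expansion in one layer}
Let $M_\ell$ be the threshold in force in \eqref{pruned} at time $\tau_\ell$, so that $M_\ell=M$ at the top. For $k\le M_\ell$, let $\tilde f^\ell_k$ be the expectation of the part of \eqref{pruned} below $\tau_\ell$. At the top this is $\Eb\Ps_k^M$, and $\tilde f^0_k=f_k(0)$.

Thus $\tilde f^\ell_k$ is an integral of $\tilde f^{\ell-1}\prod\kappa_j$ over real histories in layer $\ell$. All those with at most $KM_\ell$ particles are included, and none with more than $M_{\ell-1}$. On $\Dc_k$ define
\begin{equation}\label{cum}
E^\ell_k=\sum_{J\subset[k]}(-f(\tau_\ell))^{\otimes J^c}\tilde f^\ell_J,\qquad\text{so that}\qquad\tilde f^\ell_k=\sum_{H\subset[k]}f(\tau_\ell)^{\otimes H^c}E^\ell_H .
\end{equation}

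Let $g_\ell$ be the integral of $f(\tau_{\ell-1})^{\otimes n}\prod\kappa_j$ over ghost histories in layer $\ell$ with one root and $n\le KM_\ell$ particles. With $\e=0$ and no bound on $n$, this is the Duhamel series for \eqref{boltz}. It converges to $f(\tau_\ell)$ by \eqref{w} and Lemma \ref{l:lan}, if $\tau$ is small. Restoring $\e$ changes no velocity and moves each position by at most $n\e$. By the gradient bound in \eqref{w}, and since $2^{-KM_\ell}\le\e$,
\begin{equation}\label{def}
-f(\tau_\ell)=e_\ell-g_\ell,\qquad|e_\ell|\le C\e\,G_{b/2}.
\end{equation}

Insert \eqref{def} in the first formula of \eqref{cum}. Expand $\tilde f^\ell_J$ over layer $\ell$, and apply the second formula of \eqref{cum} at the bottom. Each of the $k$ particles is then of one of three kinds. It is a \textbf{defect}, deleted at $\tau_\ell$ with a factor $e_\ell$; or the root of a ghost tree, with a sign $-1$; or the root of a real tree. At the bottom, a set $H$ of real particles is \textbf{marked} and carries $E_H^{\ell-1}$. Every other particle is deleted with a factor $f(\tau_{\ell-1})$.

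Call a tree \textbf{extinct} if it has no marked particle. Call the layer \textbf{oversized} if it contains more than $KM_\ell$ particles.

\begin{lemma}\label{l:cancel}
In this expansion of $E_k^\ell$ we may keep only the terms in which the layer is oversized or every extinct tree has a contact.
\end{lemma}
\begin{proof}
In any other term, take the extinct tree without contact whose root has the smallest label. Switch its status between real and ghost. No trajectory changes, and all thresholds are still met. The sign is reversed. This is a measure preserving involution on these terms, so they cancel.
\end{proof}

\subsection{Proof of Proposition \ref{p:apriori}}
\pp{1: iteration}
Let $E_k$ be the cumulant at time $t$, with $k\le k_0$. Apply Lemma \ref{l:cancel} in every layer, expanding only the marked particles. This bounds $|E_k|$ by an integral over histories with a polylogarithmic number $n$ of particles.

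Let $n_D$ be the number of defects and $n_0$ the number of particles marked at time $0$. Let $n_O$ and $n_C$ be the numbers of extinct trees in layers that are and are not oversized. Put $\rho=n_D+n_0+n_O+n_C$. We have
\begin{equation}\label{facts}
k_\ell\le\rho,\qquad n_O\le2n/K,\qquad\#\{\text{forks}\}\ge n_C-k.
\end{equation}
The first holds because each particle entering a layer leads to its own defect, initial mark or extinct tree. For the second, an oversized layer has $k_\ell\le M_\ell<n/K$, and the $M_\ell$ grow geometrically. For the third, nothing lies below an extinct tree, so the contacts given by Lemma \ref{l:cancel} lie on incomparable edges.

The roots travel a total distance at most $T\sqrt{k\Ec}\le b\Ec/4+Ck$. By \eqref{w}, \eqref{init} and \eqref{def}, the integrand is therefore at most
\begin{equation}\label{integrand}
C^n\e^{n_D}(2\lambda)^{n_0}\times(\text{weight of the history}).
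\end{equation}
Recording which particles are defects or initial marks costs another $3^n$.

\pp{2: summation}
We divide the terms into four classes, using constants $\alpha$ and $n_1$. Each class excludes the previous ones.

(i) $n\le n_1k_0$. By Lemma \ref{l:count} (1), these terms contribute at most $C_L^{n_1k_0}G^{\otimes k}$.

(ii) $\rho\le\alpha n$. For given $n$ these contribute at most $2^LC^{n+L\alpha n}\tau^{(n-k)/2}G^{\otimes k}$. Fix $L$ so that $C\sqrt\tau\le1/8$, and then $\alpha$ so that $C^{L\alpha}\le2$. The bound becomes $C_L^k4^{-n}G^{\otimes k}$.

(iii) $n_D+n_0\ge\alpha n/2$. These contribute at most $C_L^n(2\lambda)^{\alpha n/2}G^{\otimes k}$. Fix $\lambda$ so that this is at most $2^{-n}G^{\otimes k}$.

(iv) The rest. If $K\ge16/\alpha$ and $n_1\ge8/\alpha$, then \eqref{facts} gives at least $\alpha n/4$ forks. Apply Proposition \ref{p:fork} with $\theta$ small enough to absorb the factor $C^n$ in \eqref{integrand}. These terms contribute $2^{-n}G^{\otimes k}$, plus a function of $L^1$ norm at most $C^n\e^{cn}$.

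Fix $n_1\ge8/\alpha$ so large that $cn_1>2d$ and $5^{-d}\alpha n_1>4$. Summing over $n$, we get $|E_k|\le C_L^{k_0}G^{\otimes k}+r$ with $\|r\|\le\e^{dk_0}$, for all $k\le k_0$. By \eqref{cum},
\[
[\Eb\Ps^M_{k_0}]_\beta\le(C_*/2)^{k_0}
\]
for some $C_*\ge2$. This constant does not depend on $h_0$, $K$, $t$ or the ensemble.

Now choose $h_0$ and $K$ as in Proposition \ref{p:prune}. Time $0$ is controlled. Suppose that all multiples of $h_0$ less than $t$ are controlled. Then $\|f_{k_0}(t)-\Eb\Ps^M_{k_0}\|\le C^{k_0}2^{-M}\le\e^{dk_0}$, so $t$ is controlled. By induction over the finitely many steps, all $t\le T$ are controlled.

\pp{3: the rate}
Take the original ensemble and $k=k_0=1$. By Proposition \ref{p:prune}, it suffices to prove $\|E_1\|\le C_L\bar\e$. By \eqref{init}, we may replace $(2\lambda)^{n_0}$ in \eqref{integrand} by $(C\e)^{\lceil5^{-d}n_0\rceil}$.

Since $\rho\ge1$, every term has a defect, an initial mark, a contact or an oversized layer. Consider classes (i) and (ii). A defect or an initial mark gives an extra factor $C\e$. A contact gives $C_Ln^C\bar\e$ by Lemma \ref{l:count} (3). An oversized layer forces $n>M\ge|\log\e|^2$, and then $\sum_{n>M}4^{-n}\le\e$. So these classes contribute $O(\bar\e)$.

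Class (iii) contributes at most $\sum_{n>n_1}C_L^n\e^{5^{-d}\alpha n/2}\le\e$. By Proposition \ref{p:fork}, class (iv) contributes at most $\sum_{n>n_1}(2^{-n}\bar\e+C^n\e^{cn})\le C\bar\e$. \qed

\section{The influence of one sphere}\label{s:inf}

\subsection{How many spheres affect a given state}
For $y\in X(t)$ put
\[
I^-(y)=\#\{z\in X:y\notin(X\setminus\{z\})(t)\},\qquad I^+(y)=\int\one_{y\notin(X\cup\{z\})(t)}\,\nu(dz),
\]
where the integral is over those $z$ that overlap no point of $X$.

\begin{lemma}\label{l:in}
For $t\le T$ we have $\Eb\sum_{y\in X(t)}I^\pm(y)^2\le C\mu$.
\end{lemma}
\begin{proof}
A polynomial $g$ of degree at most $n$ on a fixed interval $J$ satisfies
\begin{equation}\label{markov}
\|g'\|_{L^\infty(J)}\le C_J(n+1)^4\|g\|_{L^1(J)}.
\end{equation}
This is Markov's inequality combined with Nikolskii's inequality \cite{BE}.

\pp{1: removal}
Condition on $X$, and let $J=[1-\lambda,1]$. For $y\in X(t)$ let $\pi_y(p)$ be the conditional probability that $y\in X^{p,0}(t)$. It is a polynomial of degree at most $N$, with values in $[0,1]$, and $\pi_y'(1)=I^-(y)$.

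Let $g_y^M(p)$ be the conditional expectation of the mass that $\mu\Ps_1^M$, computed for $X^{p,0}$, gives to $y$. By \eqref{pruned}, $\Ps_1^M$ is a sum over subsets of the initial configuration of size at most $CM$. So $g^M_y$ is a polynomial of degree at most $CM$. Put $u_M(y)=\|\pi_y-g^M_y\|_{L^1(J)}$ and $\bar M=\lceil|\log\e|^2\rceil$. Propositions \ref{p:prune} and \ref{p:apriori} give
\[
\Eb\sum_yu_M(y)\le C\mu2^{-M}\qquad(1\le M\le\bar M).
\]

The event $N>\mu^2$ has probability at most $e^{-\mu}$ and can be discarded. Write $\pi_y$ as $g_y^M$, plus the successive differences up to $g_y^{\bar M}$, plus $\pi_y-g_y^{\bar M}$. Applying \eqref{markov} to each piece,
\[
I^-(y)\le C_1M^4+C\sum_{j=M}^{\bar M}j^4u_j(y)+C\mu^8u_{\bar M}(y).
\]
Hence $\Eb\sum_y(I^-(y)-C_1M^4)_+\le C\mu2^{-M/2}$ for $1\le M\le\bar M$. As $I^-\le\mu^2$, the claim follows from $(I^-)^2=2\int_0^{\mu^2}(I^--x)_+\,dx$.

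\pp{2: addition}
Condition on $(X,Y)$, and use $X^{1,q}$ with $q\in[0,1]$. Now $-\pi_y'(0)$ is the number $I'(y)$ of $z\in Y'$ with $y\notin(X\cup\{z\})(t)$. The same argument, with $|Y|$ in place of $N$, gives $\Eb\sum_yI'(y)^2\le C\mu$. By Mecke's formula, $\Eb(I'(y)\mid X)\ge\lambda e^{-C\e}I^+(y)$. Jensen's inequality finishes the proof.
\end{proof}

\subsection{Spreading in a short time}
Fix $h>0$. For configurations $D\subset A$, run both $A$ and $A\setminus D$ for a time $h$. Link two particles if they collide in either motion. Say that $A$ is \textbf{connected} if the graph of links is connected for some $D$. For $y\in X(t)$, let $m(y)$ be the largest size of a connected set $A\subset X(t)$ containing $y$.

\begin{lemma}\label{l:spread}
There is $h_1>0$ such that $\Eb\sum_{y\in X(t)}m(y)^a\le C_a\mu$ for all $h\le h_1$, $t\le T$ and $a\ge1$.
\end{lemma}
\begin{proof}
Let $m\le\bar M=\lceil|\log\e|^2\rceil$. Apply Lemma \ref{l:clu} with $V^2=2\sum|v_i|^2$, for each of the $2^m$ choices of $D$. By Proposition \ref{p:apriori}, the expected number of connected subsets of size $m$ is at most
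\[
\frac{(C\mu)^m}{m!}\cdot\frac{(\e^{d-1}m^2h)^{m-1}}{(m-1)!}+(C\mu\e^d)^m\le C\mu4^{-m},
\]
if $h_1$ is small. This handles all $y$ with $m(y)\le\bar M$.

If there is a larger connected set, add its links in order of time until some component has more than $\bar M/2$ elements. That component is connected and has at most $\bar M$ elements. So this event has probability at most $C\mu2^{-\bar M}$. On it we use $m(y)\le N$, \eqref{mom} and Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Proposition \ref{p:damage}}
We have $\Delta_0=1$. It suffices to pass from $t$ to $t+h$ with $h\le h_1$, for all $a$ at once. Let $X^+=X\cup\{z\}$, and put
\[
D^+=X^+(t)\setminus X(t),\qquad D^-=X(t)\setminus X^+(t),\qquad X^\circ=X(t)\cap X^+(t).
\]
Compare the evolution of $X^+(t)$ with that of $X^\circ=X^+(t)\setminus D^+$. A component of the graph of links that misses $D^+$ evolves in the same way in both. The component of $y\in D^+$ is a connected set, so it has at most $m(y)$ elements. The same applies to $X(t)$ and $D^-$. Hence
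\[
\Delta_{t+h}\le2\sum_{y\in D^+\cup D^-}m(y),
\]
where $m(y)$ is computed in the configuration that contains $y$. The sum has $\Delta_t$ terms, so
\[
\Delta_{t+h}^a\le2^a\Delta_t^{a-1}\sum_ym(y)^a\le2^a\Big(\Delta_t^{2a-1}+\sum_ym(y)^{2a}\Big).
\]
By \eqref{gnz} for $D^+$, and by definition for $D^-$,
\[
\int\sum_{y\in D^\pm}m(y)^{2a}\,d\Mb=\Eb\sum_{y\in X(t)}I^\mp(y)\,m(y)^{2a}.
\]
By Cauchy--Schwarz and Lemmas \ref{l:in} and \ref{l:spread}, this is at most $C_a\mu$. \qed

\subsection{Proof of Proposition \ref{p:cov}}
We use the commutation argument that gives the spectral gap of continuum Glauber dynamics at low density \cite{KL,BCDP}. Write $z\sim z'$ for overlap, and let
\[
\Lc F(X)=\sum_{z\in X}\big(F(X\setminus\{z\})-F(X)\big)+\int_{z\not\sim X}D_zF(X)\,\nu(dz).
\]
This generates a birth and death process with birth rate at most $\mu$. It does not explode, and it is ergodic because it returns to $\emptyset$. By \eqref{gnz}, $-\Eb(F\Lc F')=\int DF\,DF'\,d\Mb$. So for bounded scalar functions,
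\[
\mathrm{Cov}(F,F')=\int_0^\infty\!\!\int DF\cdot De^{u\Lc}F'\,d\Mb\,du .
\]

A direct computation gives $D\Lc=(\Lc'-1-A)D$. Here $\Lc'$ is the same dynamics with an extra frozen sphere at $z$, and
\[
Ag(X,z)=\int_{z'\sim z,\ z'\not\sim X}g(X,z')\,\nu(dz').
\]
The Markov semigroup $e^{u\Lc'}$ preserves $\Mb$. The positive kernel $A$ is symmetric with respect to $\Mb$ and has mass at most $C\e\le1/2$. Bounded solutions of the backward equation are unique. So $De^{u\Lc}F'$ is given by the Dyson series in $A$ applied to $DF'$. The variation of the resulting kernel has norm at most $e^{-u/2}$ on $L^2(\Mb)$.

Therefore $\mathrm{Cov}(F,F')=\int DF\cdot\mathcal KDF'\,d\Mb$, for a signed kernel $\mathcal K$ whose variation has norm at most $2$ on $L^2(\Mb)$. By truncation this extends to functions of polynomial growth.

For measure valued $F$ and $F'$, apply this identity to $F(B)$ and $F'(B')$ for Borel sets $B$ and $B'$. It shows that $\Eb(F\otimes F')-\Eb F\otimes\Eb F'$ and $\int DF\otimes\mathcal KDF'\,d\Mb$ agree on rectangles. So they are equal, and the claim follows by Cauchy--Schwarz. \qed

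\section{Proof of the lower bounds}\label{s:low}

\subsection{The excluded volume}
Let $V$ be the $f_0$-measure of the set of states overlapping some point of $X$. The mass of $f_s(t)$ does not depend on $t$, and \eqref{gnz} bounds it by $\Eb(1-V)^s$. Hence
\[
\|f_s(t)-f(t)^{\otimes s}\|\ge1-\Eb(1-V)^s\ge\tfrac12\,\Eb\min(1,sV).
\]
Since $V\le C\e^dN$, we have $\Eb V^2\le C\e^2$.

Let $B$ be the set of states overlapping $z$. By \eqref{gnz}, the number of points of $X$ in $B$ has mean at least $(1-C\e)\nu(B)$ and second factorial moment at most $\nu(B)^2$. So $\Pb(X\cap B\ne\emptyset)\ge\nu(B)/2$. Integrating against $f_0$ gives $\Eb V\ge c\e\int(\int f_0\,dv)^2dx$ for small $\e$.

By the Paley--Zygmund inequality, $V\ge c\e$ with probability at least $c$. This proves the lower bound in \eqref{sharp}, for every $d\ge2$. It also shows that $\Eb N\ge\mu(1-C\e)$, since $\Eb N=\mu(1-\Eb V)$.

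\subsection{Correlations created by collisions}
We prove \eqref{low2} by a quantitative form of Loschmidt's reversal argument; see \cite{BGSS18} for the qualitative picture. Let $d=2$. Choose $\varphi\in C_c^1$ with $|\varphi|\le1$ and $\sigma:=\int\varphi\,\mathcal Q(f(t))>0$.

\pp{1: two particles}
For small $h<t$, let $S\subset\Dc_2$ be the set of pairs that collide when run backward alone for a time $h$. On $S$ put
\[
\chi(z_1,z_2)=\sum_{i=1,2}\big(\varphi(z_i(-h))-\varphi(x_i-hv_i,v_i)\big),
\]
and put $\chi=0$ elsewhere. Then $|\chi|\le4$.

Apply Lemma \ref{l:step} with $k=1$ and $M=2$ to $X(t)$ with reversed velocities. Bound the terms $n\ge3$ by Lemma \ref{l:lan} with $\delta=\beta/2$, and by \eqref{l1}. We get
\[
\int\varphi f_1(t-h)=\int\varphi(x-hv,v)f_1(t)+\frac\mu2\int\chi f_2(t)+O(h^2)+o_\e(1).
\]
By \eqref{up} and \eqref{boltz}, this gives $\frac\mu2\int\chi f_2(t)=-h\sigma+o(h)+o_\e(1)$.

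On the other hand, parametrize $S$ by $z_1$, $v_2$, and the time and direction of the collision. The weak form of $\mathcal Q$ gives $\frac\mu2\int\chi f(t)^{\otimes2}=h\sigma+o(h)+o_\e(1)$. So we can fix $h$ such that, for small $\e$,
\begin{equation}\label{gap}
\mu\int\chi\,(f^{\otimes2}-f_2)(t)\ge2h\sigma .
\end{equation}

\pp{2: $s$ particles}
Let $2\le s\le c_t\e^{-1/2}$. Regard $S$ as a graph on $X(t)$, and put $\Gamma=\mu^{-1}\sum_y\deg(y)^2$. In integrating over positions, each edge of a spanning forest costs $C\e$ times a relative speed. So by Proposition \ref{p:apriori}, a fixed graph with $j$ components has at most $C\mu^j$ copies on average. It follows that $\Eb\Gamma^4\le C$.

Let $U=\sum_{i<j\le s}\chi(z_i,z_j)$. Then
\[
\int Uf_s=\binom s2\Eb\Big[\Theta\int\chi\,d\Pi_2(t)\Big],\qquad\Theta=\mu^{2-s}\prod_{j=2}^{s-1}(N-j)_+ .
\]
By \eqref{mom}, $\Eb\Theta^2\le e^{4s^2\e}$. By Jensen's inequality and $\Eb N\ge\mu(1-C\e)$, we have $\Eb\Theta\ge1-Cs^2\e$. So $\Eb(\Theta-1)^2\le Cs^2\e$. Since $\mu|\int\chi\,d\Pi_2(t)|\le4\Gamma$, \eqref{gap} gives for small $c_t$
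\[
\int U\,(f^{\otimes s}-f_s)\ge\binom s2\e h\sigma.
\]

Let $n_S$ be the number of pairs $i<j\le s$ with $(z_i,z_j)\in S$. The function $U\one_{n_S\le1}$ is bounded by $4$, and it differs from $U$ by at most $4n_S(n_S-1)$. Counting pairs of edges, we find
\[
\int n_S(n_S-1)f_s\le C\e^2\,\Eb\big[(s^4\Gamma^2+s^3\Gamma)\max(1,N/\mu)^s\big]\le Cs^4\e^2.
\]
The same bound holds for $f^{\otimes s}$ by \eqref{w}. Therefore
\[
4\|f_s-f^{\otimes s}\|\ge\binom s2\e h\sigma-Cs^4\e^2 .
\]
This gives \eqref{low2} for small $c_t$, and completes the proof of Theorem \ref{main}. \qed

\end{document}
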